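# Which groups satisfy a ratio ergodic theorem?

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the countable groups that have a sequence of finite sets along which the ratio ergodic theorem of Hopf and Hurewicz holds for every action. They are exactly the groups whose finitely generated subgroups have polynomial growth of bounded degree. In particular, a finitely generated group has such a sequence if and only if it is virtually nilpotent. The positive part holds for all nonsingular actions, along symmetric Følner sets. The negative part makes no assumption on the sets, and its counterexamples are free, ergodic and measure preserving.

## 1. Introduction

Throughout, $G$ is a countably infinite group with identity $e$. For a nonsingular action of $G$ on a probability space $(X,\mu)$, put

$$\omega_g=\frac{d(\mu\circ g)}{d\mu},\qquad \hat g f=(f\circ g)\,\omega_g,\qquad S_Ff=\sum_{g\in F}\hat g f .$$

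Let $\mathcal I$ be the σ-algebra of invariant sets. The problem is to decide for which $G$ there are finite sets $F_n$, depending only on $G$, such that

$$\frac{S_{F_n}f}{S_{F_n}1}\longrightarrow \mathbb E(f\mid\mathcal I)\quad\text{a.e.}\tag{1}$$

for every action and every $f\in L^1(\mu)$.

### Previous results

For $\mathbb Z$, the theorem is due to Hopf [Hop] and Hurewicz [Hu]. For locally finite groups it follows from martingale convergence. Feldman [F] proved it for $\mathbb Z^d$ under a conservativity assumption, which Hochman [H1] removed; see also [DJ].

Jarrett [J] proved it for the discrete Heisenberg groups, using a homogeneous metric with the Besicovitch covering property. Le Donne and Rigot [LR] showed that a stratified Lie group has such a metric only if its step is at most two. Jarrett states the general problem above, and asks in particular about $\mathbb Q^d$ and abelian groups of finite rank.

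In the negative direction, Hochman [H2] proved that no sequence works for $\bigoplus_{\mathbb N}\mathbb Z$. He also proved that no sequence of standard word balls works for the Heisenberg group or for nonabelian free groups. He left open whether other sequences work in these groups.

Weaker statements are known in greater generality. Groups of polynomial growth satisfy a ratio theorem with convergence in density [H2]. There are also ratio theorems in which the sets are random, or depend on the action and the function [BN, D, AP].

### The new result

We solve the problem for all countable groups.

**Theorem A.** *The following are equivalent.*

**(i)** *There is $d_0<\infty$ such that every finitely generated subgroup of $G$ has polynomial growth of degree at most $d_0$.*

**(ii)** *There is a Følner sequence of finite symmetric sets $e\in F_1\subseteq F_2\subseteq\cdots$, with union $G$, such that (1) holds for every nonsingular action and every $f\in L^1(\mu)$.*

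**(iii)** *There is a sequence of nonempty finite sets $F_n\subseteq G$ such that*

$$\frac{\sum_{g\in F_n}f(gx)}{\sum_{g\in F_n}\rho(gx)}\longrightarrow\frac{\int f\,dm}{\int\rho\,dm}\quad\text{a.e.}$$

*for every free ergodic measure-preserving action on a nonatomic standard σ-finite measure space $(X,m)$, and all $f,\rho\in L^1(m)$ with $\rho>0$.*

The sets in (iii) are not assumed to be nested, symmetric, exhausting or Følner. Together with Gromov's theorem [Gr], Theorem A gives the following.

**Corollary.** *A finitely generated group has a ratio ergodic theorem if and only if it is virtually nilpotent. A countable abelian group has one if and only if its torsion-free rank is finite.*

Thus the theorem holds for finitely generated nilpotent groups of every step, for $\mathbb Q^d$, and for the unitriangular groups over $\mathbb Q$. It fails along every sequence in every nonamenable group, in lamplighter groups, in polycyclic groups of exponential growth, and in groups of intermediate growth.

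### Outline

The implication (ii)⇒(iii) follows by applying (1) to $f/\rho$, with $\mu$ proportional to $\rho\,m$.

For (i)⇒(ii), Section 2 shows that a single colouring condition on $(F_n)$ implies (1). Section 3 constructs sets with this property from a strongly non-homogeneous gauge on a nilpotent Lie group.

For (iii)⇒(i), Section 4 sets up a way of producing counterexamples. Section 5 treats nonamenable groups by a branching random walk. Section 6 treats amenable groups by two random constructions, according to whether the $F_n$ have small or large multiplicative energy.

### Results used

Besides standard facts, we use two consequences of the theory of approximate groups. For a nonempty finite $F\subseteq G$ put

$$\mathcal E(F)=|F|^{-3}\sum_{u\in G}|F\cap Fu|^2 .$$

**Fact 1** ([BGT, Theorem 1.13]). *For each $d_0$ there is $C$ with the following property. Every finitely generated group of polynomial growth of degree at most $d_0$ has a normal subgroup of index at most $C$ which, modulo a finite normal subgroup, is nilpotent of step and Hirsch length at most $C$.*

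**Fact 2.** *For each $\varepsilon>0$ there are $c>0$ and $d_0$ with the following property. If $\mathcal E(F)\ge\varepsilon$, then $|F\cap\Gamma y|\ge c|F|$ for some $y\in G$ and some finitely generated $\Gamma\le G$ of polynomial growth of degree at most $d_0$.*

To obtain Fact 2, apply Tao's noncommutative Balog–Szemerédi–Gowers theorem [T, §5]. It gives a $K$-approximate group $H$, with $K=K(\varepsilon)$, a right translate of which contains at least $|F|/K$ points of $F$. By [BGT, Theorem 1.6], the symmetric set $H$ is covered by $O_K(1)$ cosets of a subgroup $\Gamma$ which, modulo a finite normal subgroup, is nilpotent of rank and step $O_K(1)$.

## 2. A criterion for the ratio theorem

We will use the identities

$$\omega_{gh}(x)=\omega_g(hx)\,\omega_h(x),\qquad S_F\hat s=S_{sF},\qquad \hat t\,S_F=S_{Ft},\qquad \int\phi\,\hat gf\,d\mu=\int(\phi\circ g^{-1})f\,d\mu .$$

**Definition.** An increasing sequence $(F_n)$ of nonempty finite sets is *stably Besicovitch* if there is $M$ with the following property. For every finite $A\subseteq G$ there are $n_A$ and colourings $\chi_n:F_n\to\{1,\dots,M\}$, for $n\ge n_A$, such that

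$$n_A\le m\le n,\quad h\in F_m,\quad g\in F_n,\quad \chi_m(h)=\chi_n(g)\qquad\Longrightarrow\qquad Ah^{-1}g\subseteq F_n. \tag{2}$$

The colourings may depend on $A$, but the number of colours may not.

**Theorem B.** *Let $G$ be amenable and let $(F_n)$ be stably Besicovitch. Then $(F_n)$ is a Følner sequence, and (1) holds for every nonsingular action and every $f\in L^1$.*

For example, let $F_n$ be the ball of radius $n$ in $\mathbb Z^d$ for a norm on $\mathbb R^d$. Partition the unit ball into finitely many cells of diameter at most $1/2$, and colour $g\in F_n$ by the cell containing $g/n$. Equal colours give $\|g-h\|\le n-m/2$, so (2) holds. This recovers the $\mathbb Z^d$ theorem of [H1].

To prove Theorem B, discard finitely many terms so that $n_{\{e\}}=1$. Taking $h=g$ in (2) shows that $e\in F_n$. Put

$$f^*=\sup_n\frac{S_{F_n}|f|}{S_{F_n}1}.$$

The first step is the standard deduction of a maximal inequality from a covering property, as in [Be, F, H1].

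**Lemma 2.1.** *For all $\lambda>0$, $\mu(f^*>\lambda)\le M\|f\|_1/\lambda$. Consequently $\|f^*\|_2\le C_M\|f\|_2$.*

*Proof.* Let $E\subseteq G$ be finite, and let an index $n(t)$ be given for each $t\in E$. Go through $E$ in order of nonincreasing $n(t)$, and select $F_{n(t)}t$ whenever $t$ is not yet covered. The selected sets cover $E$.

They have multiplicity at most $M$. Indeed, suppose that $gt=ht'$, where $g\in F_{n(t)}$, $h\in F_{n(t')}$, and $t'$ was selected after $t$. If $g$ and $h$ had the same colour, then $t'=h^{-1}gt\in F_{n(t)}t$, which is impossible.

Fix $q$, and let $Z$ be the set where $S_{F_n}|f|>\lambda S_{F_n}1$ for some $n\le q$. Let $\Omega\subseteq G$ be finite, fix $x$, and put $E=\{t\in\Omega:tx\in Z\}$. Each $t\in E$ has an index $n(t)\le q$ with $S_{F_{n(t)}t}|f|(x)>\lambda S_{F_{n(t)}t}1(x)$. The selection above gives

$$S_\Omega 1_Z(x)\le\frac M\lambda\, S_{F_q\Omega}|f|(x).$$

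Integrating, $|\Omega|\mu(Z)\le M\lambda^{-1}|F_q\Omega|\,\|f\|_1$. By amenability, $|F_q\Omega|/|\Omega|$ can be taken arbitrarily close to $1$. Now let $q\to\infty$. The $L^2$ bound follows by Marcinkiewicz interpolation, since $\|f^*\|_\infty\le\|f\|_\infty$. ∎

The main step is an analogue of the Chacon–Ornstein lemma. Its proof replaces the dimension arguments of [H1, J] by a second-moment estimate.

**Proposition 2.2.** *Fix $s\in G$ and let $\Delta_n=\{g\in F_n:sg\notin F_n\}$. Then $S_{\Delta_n}1/S_{F_n}1\to0$ a.e.*

*Proof.* Write $b_n=S_{\Delta_n}1/S_{F_n}1\in[0,1]$, and suppose that $\int\limsup b_n\,d\mu>a>0$. Choose finite intervals of integers $I_1<I_2<\cdots$ with

$$\int\max_{n\in I_j}b_n\,d\mu\ge a.$$

Let $n_j(x)\in I_j$ be the least index attaining the maximum at $x$. Fix a nonprincipal ultrafilter on $\mathbb N$. Limits in this proof, and the word "most", refer to this ultrafilter.

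Let $A$ be a finite set containing $e$, with colourings as in (2). For $\min I_j\ge n_A$ and $1\le i\le M$ define

$$k_j^i(x,g)=\frac{\mathbf 1\big[g\in\Delta_{n_j(x)},\ \chi_{n_j(x)}(g)=i\big]}{S_{F_{n_j(x)}}1(x)},\qquad u_j^i(y)=\sum_h k_j^i(h^{-1}y,h).$$

Then

$$\int f\,u_j^i\,d\mu=\int\sum_g k_j^i(x,g)\,\hat gf(x)\,d\mu(x).\tag{3}$$

Put $J_A(j,l)=\sum_i\int u_j^iu_l^i\,d\mu$.

*Lower bound.* The absolute value of (3) is at most $\|f^*\|_2$, so $\|u_j^i\|_2\le C_M$. Taking $f=1$ gives $\sum_i\int u^i_j\,d\mu\ge a$. Let $u^i$ be the weak limit of $u_j^i$ in $L^2$. By Cauchy–Schwarz,

$$\lim_j\lim_l J_A(j,l)=\sum_i\|u^i\|_2^2\ge a^2/M.\tag{4}$$

*Upper bound.* Let $j<l$. Apply (3) to $u_l^i$ with $f=u_j^i$, and substitute $g=hv$. This gives

$$J_A(j,l)=\int\sum_v\omega_v(x)\Big[\sum_{i,h}k_l^i(x,hv)\,k_j^i(vx,h)\,\omega_h(vx)\Big]d\mu(x).$$

Write $n=n_l(x)$. The bracket is at most $1/S_{F_n}1(x)$, because $\sum_{i,h}k_j^i(y,h)\omega_h(y)\le1$ for every $y$.

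If the bracket is nonzero, there are $m\in I_j$ and $h\in F_m$ such that $hv\in\Delta_n$ and $\chi_m(h)=\chi_n(hv)$. Then $Av\subseteq F_n$ by (2), whereas $shv\notin F_n$. Write

$$F^A=\{v:Av\subseteq F\},\qquad A'=A\cup sF_{\max I_j}.$$

We have shown that

$$J_A(j,l)\le\int\frac{S_{F_n^A\setminus F_n^{A'}}1(x)}{S_{F_n}1(x)}\,d\mu(x),\qquad n=n_l(x).\tag{5}$$

*Iteration.* Start with $A_1=\{e\}$. Given $A_p$, use (4) to choose $j_p$ such that $J_{A_p}(j_p,l)>a^2/(2M)$ for most $l$. Then put $A_{p+1}=A_p\cup sF_{\max I_{j_p}}$.

For any $P$, a single index $l>j_1,\dots,j_P$ satisfies the first $P$ of these inequalities. For each $n$, the sets $F_n^{A_p}\setminus F_n^{A_{p+1}}$ are disjoint subsets of $F_n$. Summing (5) over $p\le P$ therefore gives $Pa^2/(2M)\le1$. This is false for large $P$. ∎

*Proof of Theorem B.* Proposition 2.2 for the one-point space says that $(F_n)$ is Følner.

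By Lemma 2.1, the functions satisfying (1) form a closed subspace of $L^1$. This subspace contains the bounded invariant functions. If $f$ and $\hat sf$ are both bounded, then

$$|S_{F_n}(f-\hat sf)|\le\|f\|_\infty\, S_{F_n\setminus sF_n}1+\|\hat sf\|_\infty\, S_{F_n\setminus s^{-1}F_n}1 .$$

Since $\mathbb E(f-\hat sf\mid\mathcal I)=0$, Proposition 2.2 shows that $f-\hat sf$ satisfies (1). Such $f$ are dense in $L^1$, by truncation to the sets $\{|f|\le k,\ \omega_s\circ s^{-1}\le k\}$. So the subspace contains $f-\hat sf$ for all $f\in L^1$ and $s\in G$.

A function in $L^\infty$ that annihilates all these coboundaries is invariant. If it also annihilates the bounded invariant functions, it is zero. By Hahn–Banach, the subspace is all of $L^1$. ∎

## 3. Construction of the sets: (i) implies (ii)

Assume (i). Then $G$ is amenable, so it suffices to construct a symmetric, exhausting, stably Besicovitch sequence. Write $G$ as an increasing union of finitely generated subgroups $G_n$.

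### 3.1 Reduction to a Lie group

**Lemma 3.1.** *There are a connected, simply connected nilpotent Lie group $N$, a finite group $K$ acting on $N$ by automorphisms, and a homomorphism $\pi:G\to K\ltimes N$ whose restriction to each $G_n$ has finite kernel and discrete image.*

*Proof.* Let $G_n'\trianglelefteq G_n$ be given by Fact 1. Along a subsequence, the indicator functions of $G_n'$ converge pointwise. The limit is the indicator of a normal subgroup $G'\trianglelefteq G$ of index at most $C$. Every finitely generated subgroup of $G'$ lies in some $G_n'$.

In a finitely generated finite-by-nilpotent group, the torsion elements form a finite normal subgroup. Hence the torsion elements of $G'$ form a subgroup $T\trianglelefteq G$, and each $T\cap G_n$ is finite. The group $Q=G'/T$ is torsion-free and nilpotent. Its finitely generated subgroups have Hirsch length at most $C$.

We use Malcev's theory [R, Chapter II]. Choose a finitely generated $Q_0\le Q$ of maximal Hirsch length, and let $N$ be its real Malcev completion. Every finitely generated subgroup of $Q$ containing $Q_0$ contains it with finite index. Such a subgroup therefore embeds as a lattice in $N$, by a unique extension of the embedding of $Q_0$. Thus $Q$ embeds in $N$, its finitely generated subgroups are discrete, and its automorphisms extend uniquely to $N$.

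In particular, $G/T$ acts on $N$, extending its conjugation action on $Q$. Form

$$L=\big(N\rtimes (G/T)\big)\big/\{(q^{-1},q):q\in Q\}.$$

This is a Lie group containing $G/T$, with identity component $N$ and finite component group $G/G'$. A maximal compact subgroup $K$ of $L$ meets every component [Hs, Chapter XV]. It meets $N$ trivially, since $N$ has no nontrivial compact subgroup. So $K$ is finite and $L=K\ltimes N$.

Let $\pi$ be the natural map $G\to L$. Its kernel is $T$. The group $\pi(G_n)$ is discrete, because $\pi(G_n)\cap N=\pi(G_n\cap G')$ is a finitely generated subgroup of $Q$. ∎

### 3.2 A gauge

Identify $N$ with its Lie algebra by the exponential map, so that $g^{-1}=-g$. Choose a $K$-invariant Euclidean norm. Taking orthogonal complements in the lower central series gives a $K$-invariant decomposition $N=V_1\oplus\cdots\oplus V_r$. Write $g=(g_1,\dots,g_r)$. By the Baker–Campbell–Hausdorff formula,

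$$(ah^{-1}g)_i=a_i-h_i+g_i+P_i(a,h,g),\tag{6}$$

where $P_i$ is a polynomial map involving only coordinates of index less than $i$. We regard $N_i=V_1\oplus\cdots\oplus V_i$ as a quotient group of $N$.

Define

$$\Phi_0=0,\qquad \Phi_i(g)=|g_i|+\exp\Phi_{i-1}(g).$$

The function $\Phi_i$ is defined on $N_i$, and hence on $N$. It is continuous, symmetric and $K$-invariant, and $\Phi_i(g)\ge|g_1|+\cdots+|g_i|$. The purpose of the exponential is that a decrease of $\Phi_{i-1}$ by one unit outweighs the polynomial error in (6).

**Lemma 3.2.** *For each $i$ there is $M_i$ such that, for every nonempty bounded $A\subseteq N_i$, there is a colouring $\chi$ of $N_i$ with $M_i$ colours and the following property. For every bounded $B\subseteq N_i$ there is a bounded $B'\subseteq N_i$ such that*

$$\Phi_i(ah^{-1}g)\le\Phi_i(g)-1\qquad\text{whenever } a\in A,\ h\in B,\ g\notin B',\ \chi(h)=\chi(g).$$

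*Proof.* For $i=0$ take $B'=N_0$, so that there is nothing to prove. Let $i\ge1$. Denote projection to $N_{i-1}$ by a bar, and write $g=(\bar g,z)$ and $h=(\bar h,w)$. Let $\bar\chi$ be the colouring of $N_{i-1}$ associated with $\bar A$. Define

$$J(\bar h,\bar g)=\sup_{a\in A}\Big[\exp\Phi_{i-1}(\bar a\bar h^{-1}\bar g)-\exp\Phi_{i-1}(\bar g)+\big|a_i+P_i(\bar a,\bar h,\bar g)\big|\Big].$$

By (6), for $a\in A$,

$$\Phi_i(ah^{-1}g)-\Phi_i(g)\le J(\bar h,\bar g)+|z-w|-|z|.\tag{7}$$

The function $J$ is bounded on bounded sets. Suppose that $\bar h$ stays in a bounded set and that $\bar\chi(\bar g)=\bar\chi(\bar h)$. By the induction hypothesis, for $\bar g$ outside a bounded set,

$$J(\bar h,\bar g)\le-\tfrac12\exp\Phi_{i-1}(\bar g)+C\big(1+\Phi_{i-1}(\bar g)\big)^C\tag{8}$$

with a constant $C$. The right side tends to $-\infty$ as $\bar g\to\infty$. It follows that

$$\Theta(\bar h)=2+2\sup\big\{\max(J(\bar h,\bar g),0):\ \bar\chi(\bar g)=\bar\chi(\bar h)\big\}$$

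is finite, and is bounded on bounded sets.

Partition the unit sphere of $V_i$ into finitely many cells of diameter at most $1/2$. Colour $(\bar g,z)$ by $\bar\chi(\bar g)$ together with one further label. This label is "low" if $|z|<\Theta(\bar g)$, and is the cell of $z/|z|$ otherwise. The number of colours does not depend on $A$.

Let $B$ be bounded, with $|w|\le\beta$ on $B$. Let $h\in B$ and $g$ have the same colour. By (8), there is a bounded set $B''\subseteq N_{i-1}$, depending only on $A$ and $B$, such that $J(\bar h,\bar g)\le-\beta-1$ when $\bar g\notin B''$. In that case (7) is at most $-1$.

Now suppose that $\bar g\in B''$ and $|z|\ge\max(\beta,\sup_{B''}\Theta)$. Then $g$ is not low, so neither is $h$. Thus $|w|\ge\Theta(\bar h)$, and the directions of $z$ and $w$ differ by at most $1/2$. Since $|z|\ge|w|$,

$$|z-w|\le(|z|-|w|)+\tfrac12|w| .$$

So (7) is at most $J(\bar h,\bar g)-\Theta(\bar h)/2\le-1$.

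The elements $g$ not covered by these two cases form a bounded set. ∎

### 3.3 The averaging sets

For $R\ge1$ put $\ell_0=0$, $\ell_1=R$, and $\ell_i=\exp(2\ell_{i-1})$ for $i\ge2$. Define

$$B(R)=\{g\in N:\ \Phi_i(g)\le\ell_i\ \text{ for }1\le i\le r\}.$$

These sets are compact, symmetric and $K$-invariant, and they contain the identity. They increase with $R$ and eventually contain any bounded set.

*Two points at the same scale.* Partition the unit ball of each $V_i$ into finitely many cells of diameter at most $1/2$. The *$R$-type* of $g\in B(R)$ is the list of the cells containing the points $g_i/\ell_i$. If $A\subseteq N$ is bounded and $R$ is large enough in terms of $A$, then

$$g,h\in B(R)\text{ have the same $R$-type}\quad\Longrightarrow\quad Ah^{-1}g\subseteq B(R).\tag{9}$$

Indeed, (6) and induction on $i$ give, with $C=C(A)$,

$$\Phi_i(ah^{-1}g)\le\tfrac12\ell_i+C(1+\ell_{i-1})^C+\exp\ell_{i-1}\le\ell_i .$$

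*Two points at different scales.* Let $A_k$ be the Euclidean ball of radius $k$ in $N$. Apply Lemma 3.2 to its projections to $N_1,\dots,N_r$, and let $\chi^{(k)}$ be the common refinement on $N$ of the resulting colourings. It has at most $M_1\cdots M_r$ colours.

Choose $1\le R_1<R_2<\cdots$, tending to infinity, such that

$$\Phi_i(ah^{-1}g)\le\max\big(\Phi_i(g),R_n\big)\tag{10}$$

whenever $i\le r$, $k\le n$, $a\in A_k$, $h\in B(R_{n-1})$, $g\in N$ and $\chi^{(k)}(h)=\chi^{(k)}(g)$. This is possible by Lemma 3.2. Given $R_{n-1}$, the left side of (10) is less than $\Phi_i(g)$ unless the projection of $g$ to $N_i$ lies in a certain bounded set. On that set the left side is bounded.

Now put

$$F_n=G_n\cap\pi^{-1}\big(K\,B(R_n)\big).$$

These sets are finite by Lemma 3.1. They are symmetric and increasing, and they exhaust $G$.

Let $A\subseteq G$ be finite, and choose $k$ with $\pi(A)\subseteq KA_k$. For $g\in F_n$ write $\pi(g)=\sigma g_0$, with $\sigma\in K$ and $g_0\in B(R_n)$. Colour $g$ by the triple consisting of $\sigma$, $\chi^{(k)}(g_0)$ and the $R_n$-type of $g_0$. The number of colours is independent of $A$ and $n$.

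Suppose that $h\in F_m$ and $g\in F_n$ have the same colour, where $n\ge m$ and $m$ is large in terms of $A$. Let $a\in A$, and write $\pi(a)=\sigma'a_0$ with $a_0\in A_k$. Then $ah^{-1}g\in G_n$ and

$$\pi(ah^{-1}g)=\sigma'\,a_0h_0^{-1}g_0 .$$

The element $a_0h_0^{-1}g_0$ lies in $B(R_n)$, by (9) if $m=n$ and by (10) if $m<n$. So (2) holds, and Theorem B proves (ii). ∎

**Remark.** We may take $R_n$ so large that $F_{n-1}^2\subseteq F_n$. The $F_n$ are then the integer balls of the proper right-invariant metric in which distinct points $g,h$ are at distance $\min\{n\ge1:gh^{-1}\in F_n\}$. So the main theorem of [J] holds, in its metric form, for every group satisfying (i).

## 4. Consequences of a ratio theorem

For the rest of the paper, $(F_n)$ is a sequence as in (iii). For a measure-preserving action we write $S_nf=\sum_{g\in F_n}f\circ g$. For a function $\phi$ on $G$ and a set $E\subseteq G$ we write $\phi(E)=\sum_{t\in E}\phi(t)$.

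**Lemma 4.1.**

**(a)** *For every measure-preserving action on a standard σ-finite measure space, and all integrable $f,\rho\ge0$,*

$$\sup_n\frac{S_nf}{1+S_n\rho}<\infty\quad\text{a.e. on }\{\rho>0\}.$$

**(b)** *If a unitary representation $\sigma$ of $G$ has no nonzero invariant vector, then $|F_n|^{-1}\sum_{g\in F_n}\sigma(g^{-1})\to0$ strongly.*

*Proof.* (a) Taking the product with a Bernoulli shift, we may assume that the action is free. By ergodic decomposition [GS], we may also assume that it is ergodic and that $\rho\neq0$.

If the measure is atomic, then $S_nf(x)\le\sum_{g\in G}f(gx)<\infty$. Otherwise, apply (iii) to both $f$ and $\rho$, with a common strictly positive denominator. This shows that $S_nf/S_n\rho$ has a finite limit a.e.

(b) Consider a probability-preserving action. By the same reductions and (iii), the averages $S_nf/|F_n|$ of a bounded function converge a.e. to $\mathbb E(f\mid\mathcal I)$. So the averaging operators converge strongly on $L^2$ to the projection onto the invariant functions.

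We may assume that $\sigma$ is separable. As a real orthogonal representation, it embeds in the Koopman representation of its Gaussian action [BHV, Appendix A.7]. Its averages therefore converge to invariant vectors of $\sigma$, which are zero. ∎

All our counterexamples come from the next lemma. It uses the classical Mackey action of a cocycle.

Let a countable group $\Lambda$ act freely on a standard probability space $Y$, preserving the measure. Let $\alpha:\Lambda\times Y\to G$ be a measurable cocycle, so that $\alpha(\gamma\gamma',y)=\alpha(\gamma,\gamma'y)\alpha(\gamma',y)$. Put

$$\mathcal N_y(E)=\#\{\gamma\in\Lambda:\alpha(\gamma,y)\in E\}.$$

**Lemma 4.2.** *Suppose that $\mathcal N_y(E)<\infty$ almost surely for every finite $E$. Suppose that there are finite subgroups $\Lambda_k\le\Lambda$ and measurable maps $b_k:Y\to G$ with*

$$\alpha(\gamma,y)=b_k(\gamma y)\,b_k(y)^{-1}\qquad(\gamma\in\Lambda_k).\tag{11}$$

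*If the functions $\phi_k:G\to[0,\infty)$ satisfy $\sum_k\phi_k(G)/|\Lambda_k|<\infty$, then almost surely*

$$\sup_{n,k}\frac{\phi_k(F_nb_k(y))}{1+\mathcal N_y(F_n)}<\infty .$$

*Proof.* Give $G\times Y$ the product of counting measure and the measure of $Y$. The formula

$$\gamma(g,y)=(g\,\alpha(\gamma,y)^{-1},\gamma y)$$

defines a free measure-preserving action of $\Lambda$. It commutes with left translation by $G$.

After removing an invariant null set, each $\Lambda$-orbit meets each slice $\{g\}\times Y$ in a finite set. Hence there is a Borel fundamental domain: enumerate $G$, take the first slice that the orbit meets, and take the least point there in a Borel linear order. The quotient $X=(G\times Y)/\Lambda$ is therefore a standard σ-finite measure space with a measure-preserving action of $G$. Summing a nonnegative integrable function over $\Lambda$-orbits gives an integrable function on $X$.

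Let $\rho$ and $f$ be obtained in this way from

$$\mathbf 1[g=e]\qquad\text{and}\qquad\sum_k\frac{\phi_k(g\,b_k(y))}{|\Lambda_k|}.$$

Then $\rho(e,y)\ge1$ and $S_n\rho(e,y)=\mathcal N_y(F_n)$. By (11), the element $g\,b_k(y)$ is constant on $\Lambda_k$-orbits. So $f(g,y)\ge\phi_k(gb_k(y))$ for every $k$. Now apply Lemma 4.1(a). ∎

## 5. Nonamenable groups

**Proposition 5.1.** *If (iii) holds, then $G$ is amenable.*

*Proof.* Suppose that $G$ is nonamenable. For a finite positive measure $\nu$ on $G$, let $\|\nu\|_{\rm op}$ be the norm of convolution by $\nu$ on $\ell^2(G)$. This norm is monotone in $\nu$, submultiplicative, and unchanged under $g\mapsto g^{-1}$.

For a nonempty finite $U\subseteq G$, let $r(U)>0$ be the minimum of $\|\nu\|_{\rm op}$ over probability measures on $U$. Restricting a measure to $U$ shows that

$$\nu(U)\le\|\nu\|_{\rm op}/r(U)\qquad\text{for every finite positive measure }\nu\text{ on }G.\tag{12}$$

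By the Hulanicki–Reiter theorem [BHV, Appendix G.3], no representation of the reduced algebra $C_r^*(G)$ has a nonzero $G$-invariant vector. By Lemma 4.1(b), every state of $C_r^*(G)$ therefore tends to zero on the elements $|F_n|^{-1}\sum_{g\in F_n}g^{-1}$. States span the dual space, so these elements tend to zero weakly. By Mazur's theorem, they have convex combinations of arbitrarily small norm.

So there are sets $U_k$, each a finite union of sets $F_n$, with

$$r_k:=r(U_k)\le32^{-k}\qquad(k\ge1).$$

Let $\nu_k$ be a probability measure on $U_k$ attaining the minimum. Let $\Lambda_k$ be cyclic of order $\lceil4^k/r_k\rceil$, and let $\Lambda$ be the free product of the $\Lambda_k$.

Let $Y$ be the Bernoulli shift of $\Lambda$ with base $\prod_k(U_k,\nu_k)$. This action is essentially free. Let $b_k(y)$ be the inverse of the $k$-th coordinate of the symbol at the identity. The variables $b_k(\gamma y)^{-1}$, indexed by the pairs $(k,\gamma)$, are then independent with laws $\nu_k$.

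Define $\alpha$ on each $\Lambda_k$ by (11). It extends uniquely to a cocycle of the free product.

Let $\gamma=\gamma_l\cdots\gamma_1$ be a reduced word, with $\gamma_j\in\Lambda_{k_j}$. Put $v_0=e$ and $v_j=\gamma_j\cdots\gamma_1$. Then $\alpha(\gamma,y)$ is the ordered product, for $j=l,\dots,1$, of

$$b_{k_j}(v_jy)\,b_{k_j}(v_{j-1}y)^{-1}.$$

The $v_j$ are distinct and $k_j\ne k_{j+1}$, so these $2l$ variables are independent. The law of $\alpha(\gamma,\cdot)$ thus has operator norm at most $\prod_jr_{k_j}^2$. Moreover,

$$\sum_k(|\Lambda_k|-1)\,r_k^2\le\sum_k4^kr_k\le\tfrac17 .$$

Summing (12) over all reduced words gives

$$\mathbb E\,\mathcal N_y(U)\le\frac1{r(U)}\sum_{l\ge0}7^{-l}\le\frac2{r(U)}$$

for every nonempty finite $U$. In particular $\mathcal N_y(U)$ is finite almost surely. By Markov's inequality and Borel–Cantelli, almost surely $\mathcal N_y(U_k)\le k^2/r_k$ for all large $k$.

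Take $\phi_k=(2^k/r_k)\mathbf 1_{\{e\}}$, so that $\sum_k\phi_k(G)/|\Lambda_k|\le1$. For each $k$ and $y$ there is an $n$ with $b_k(y)^{-1}\in F_n\subseteq U_k$. For this $n$, and all large $k$,

$$\frac{\phi_k(F_nb_k(y))}{1+\mathcal N_y(F_n)}\ge\frac{2^k}{1+k^2}.$$

This contradicts Lemma 4.2. ∎

## 6. Amenable groups

We now assume (iii) and that $G$ is amenable.

### 6.1 Random fields that cannot exist

Let $D\subseteq G$ be finite and nonempty, and let $\lambda>0$. Consider random functions $\kappa:G\to[0,1]$ and $f:G\to[0,\infty)$ whose joint law is invariant under right translations, with

$$\mathbb E\kappa(e)=\mathbb Ef(e)=m>0 .$$

Put

$$d\mathbb P_\kappa=\frac{\kappa(e)}m\,d\mathbb P,\qquad\Sigma_n(d)=\sum_{a\in D}\kappa(a^{-1}F_nd).$$

We call $(\kappa,f)$ a *$(D,\lambda)$-field* if there is a finite set of indices $I$ such that, for every $d\in D$,

$$\mathbb P_\kappa\Big(\exists n\in I:\ f(F_nd)\ge\lambda\big(1+\Sigma_n(d)\big)\Big)\ge\tfrac12.\tag{13}$$

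In the next proof, $\kappa$ prescribes where copies of $D$ are placed. Its second step is a cutting-and-stacking construction of the kind used in [H2].

**Lemma 6.1.** *There are $D$ and $\lambda$ for which no $(D,\lambda)$-field exists.*

*Proof.* Suppose that such fields exist for all $D$ and $\lambda$.

*Step 1: finite configurations.* Let $D,W\subseteq G$ be finite and nonempty, and let $L>0$. We claim that there are a nonempty finite $C\subseteq G$, a finite set of indices $I$, and a function $\phi\ge0$ on $G$ with the following properties.

- $c'c^{-1}\notin W$ for distinct $c,c'\in C$.
- $\phi(G)\le|C|$.
- For at least $|D||C|/25$ pairs $(d,c)\in D\times C$, there is $n\in I$ with
$$\phi(F_ndc)\ge L\big(1+|F_ndc\cap DC|\big).\tag{14}$$

Put $q=1/(2|W|)$, and take a $(D,\lambda)$-field with $\lambda=100|D|L/q$. Given the field, form a set $C_0$ by including each $t\in G$ independently with probability $q\kappa(t)$. Let $C_1$ consist of those $t\in C_0$ for which $Wt$ contains no other point of $C_0$. Call $(d,c)\in D\times G$ *good* if $c\in C_1$ and, for some $n\in I$,

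$$f(F_ndc)\ge\frac{\lambda}{4|D|}\big(1+|F_ndc\cap DC_1|\big).$$

Fix $d$. Condition on a realization of the field for which the event in (13) holds, with witness $n$. Condition also on $e\in C_0$. The probability that $e\notin C_1$ is at most $1/2$. We have $|F_nd\cap DC_1|\le|D|+Z$, where

$$Z=\sum_{a\in D}\big|a^{-1}F_nd\cap(C_0\setminus\{e\})\big|$$

has conditional mean at most $\Sigma_n(d)$. So $Z>4\Sigma_n(d)$ has probability at most $1/4$. Thus $(d,e)$ is good with conditional probability at least $1/4$. By (13) and stationarity, every pair $(d,c)$ is good with probability at least $qm/8$.

Let $U=\bigcup_{n\in I}F_n$. By amenability there is a nonempty finite $\Omega$ with $|UD\Omega|\le2|\Omega|$. Put $C=C_1\cap\Omega$, and let $Z'$ be the number of good pairs in $D\times\Omega$. Then

$$\mathbb EZ'\ge\tfrac18\,qm|D||\Omega|,\qquad\mathbb E\big(|C|+qf(UD\Omega)\big)\le3qm|\Omega| .$$

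Since $1/8>3/25$, some realization satisfies

$$|D||C|\ge Z'>\frac{|D|}{25}\big(|C|+qf(UD\Omega)\big).$$

For this realization, the set $C$ and the function $\phi=(q/25)f\mathbf 1_{UD\Omega}$ have the required properties.

*Step 2: iteration.* Enumerate $G=\{g_1,g_2,\dots\}$ and put $D_0=E_0=\{e\}$. At stage $k\ge1$, apply Step 1 with

$$D=D_{k-1},\qquad W=D_{k-1}^{-1}E_{k-1}D_{k-1},\qquad L=4^k .$$

Denote the output by $C^{(k)}$, $I_k$ and $\phi$. Put

$$\phi_k=2^{-k}\phi,\qquad D_k=D_{k-1}C^{(k)},\qquad E_k=E_{k-1}\cup\{g_k\}\cup\bigcup_{n\in I_k}F_n .$$

By the choice of $W$, multiplication $C^{(1)}\times\cdots\times C^{(k)}\to D_k$ is a bijection.

Let $Y=\prod_kC^{(k)}$, with the product of the uniform measures. Identify each set $C^{(k)}$ with a cyclic group of the same cardinality. Let $\Lambda$ be the direct sum of these cyclic groups, acting on $Y$ coordinatewise, and let $\Lambda_k$ be the sum of the first $k$. Put $b_k(y)=y_1\cdots y_k$, the product being taken in $G$. The formulas (11) are consistent as $k$ varies, so they define a cocycle $\alpha$.

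If $\gamma\in\Lambda_l\setminus\Lambda_{l-1}$, then $\alpha(\gamma,y)\in D_{l-1}c'c^{-1}D_{l-1}^{-1}$ for distinct $c,c'\in C^{(l)}$. Hence $\alpha(\gamma,y)\notin E_{l-1}$. It follows that

$$\mathcal N_y(E)=|E\,b_k(y)\cap D_k|\qquad\text{for all }E\subseteq E_k .$$

In particular, $\mathcal N_y$ is finite on finite sets. Also $\sum_k\phi_k(G)/|\Lambda_k|\le1$.

By (14), for each $k$ the event

$$\exists n:\quad\phi_k(F_nb_k(y))\ge2^k\big(1+\mathcal N_y(F_n)\big)$$

has probability at least $1/25$. With probability at least $1/25$, it therefore occurs for infinitely many $k$. This contradicts Lemma 4.2. ∎

### 6.2 Small energy

**Proposition 6.2.** *We have $\inf_n\mathcal E(F_n)>0$.*

*Proof.* Suppose not. We construct a $(D,\lambda)$-field for arbitrary $D$ and $\lambda$, contradicting Lemma 6.1.

Choose $\varepsilon\in(0,1)$ with $5\varepsilon|D|^2\lambda\le1$. Then choose $F=F_n$ with

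$$|D|\sqrt{\mathcal E(F)}\le(\varepsilon/2)^{2|D|}.\tag{15}$$

Let $P_a$, for $a\in D$, be independent random subsets of $G$, each containing every point independently with probability $\varepsilon/|F|$. A given set of size $|F|$ meets $P_a$ with probability

$$m_0=1-(1-\varepsilon/|F|)^{|F|}\ge\varepsilon/2 .$$

Put $m=m_0^{|D|}$ and

$$\kappa(t)=\prod_{a\in D}\mathbf 1[Fat\cap P_a\ne\emptyset],\qquad f=\frac{m|F|}{\varepsilon|D|}\sum_{a\in D}\mathbf 1_{P_a}.$$

The pair is right-stationary, and both functions have mean $m$. When $\kappa(e)=1$,

$$f(Fd)\ge\frac{m|F|}{\varepsilon|D|}\qquad\text{for every }d\in D.\tag{16}$$

Write $r(u)=|F\cap Fu|/|F|$. If $P_a$ meets both $Fa$ and $Fau$, then it meets their intersection or it meets both of their set differences. This has probability at most $r(aua^{-1})+m_0^2$. Multiplying over $a$, and using that probabilities are at most $1$, we get

$$\mathbb E[\kappa(e)\kappa(u)]\le m^2+\sum_{a\in D}r(aua^{-1}).$$

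By Cauchy–Schwarz, the sum of $r$ over any set of size $|F|$ is at most $|F|\sqrt{\mathcal E(F)}$. Hence, by (15),

$$\mathbb E[\kappa(e)\Sigma_n(d)]\le|D||F|\Big(m^2+|D|\sqrt{\mathcal E(F)}\Big)\le2m^2|D||F| .$$

Also $1/|F|\le\mathcal E(F)\le m$. By Markov's inequality,

$$1+\Sigma_n(d)\le5m|D||F|$$

with $\mathbb P_\kappa$-probability at least $1/2$. Together with (16), this gives (13) with $I=\{n\}$. ∎

### 6.3 Large energy, and the end of the proof

By Proposition 6.2 and Fact 2, there are constants $c\in(0,1]$ and $d_0$, elements $y_n$, and finitely generated subgroups $\Gamma_n$ of growth degree at most $d_0$, such that

$$|F_n\cap\Gamma_ny_n|\ge c|F_n|.\tag{17}$$

Pass to a subsequence along which the indicators of the $\Gamma_n$ converge pointwise, to the indicator of a subgroup $\Gamma$. Every finitely generated subgroup of $\Gamma$ lies in some $\Gamma_n$. Growth degree is unchanged by passing to a subgroup of finite index. So if $\Gamma$ or some $\Gamma_n$ has finite index in $G$, then (i) holds.

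Suppose instead that all these subgroups have infinite index. We again construct a $(D,\lambda)$-field for arbitrary $D$ and $\lambda$. A random weight on the cosets of $\Gamma_n$ will give a large ratio at scale $n$, with small but fixed probability. We then multiply the weights from many scales.

*Nonconcentration.* For $H\le G$ and $b\in G$ put

$$\theta_n(H,b)=|F_n|^{-2}\,\#\{(g,g')\in F_n\times F_n:\ Hbg=Hbg'\}.$$

This is the squared norm of $|F_n|^{-1}\sum_{g\in F_n}\mathbf 1_{\{g^{-1}b^{-1}H\}}$ in $\ell^2(G/H)$. By Lemma 4.1(b),

$$\theta_n(H,b)\to0\qquad\text{whenever $H$ has infinite index.}\tag{18}$$

Taking $H$ trivial shows that $|F_n|\to\infty$.

*Choice of a translate.* Fix $\delta\in(0,c/2)$ with $16\delta|D|\lambda\le c$. Choose a finite set $P$ of at least $|D|/\delta$ elements lying in distinct cosets $\Gamma p$. For large $n$ they also lie in distinct cosets $\Gamma_np$. So for each $a\in D$ and $g\in F_n$, at most one $p\in P$ has $pa^{-1}g\in\Gamma_ny_n$. Averaging over $P$ and passing to a further subsequence, we obtain a fixed $p$ such that

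$$\sum_{a\in D}|pa^{-1}F_n\cap\Gamma_ny_n|\le\delta|F_n|\qquad\text{for all }n.\tag{19}$$

*One scale.* Let $\psi_n$ be a random function on $G$ that is constant on each coset $\Gamma_nt$. Its values on different cosets are independent, equal to $1$ with probability $\delta$ and to $\delta$ otherwise. Its law is right-invariant, and its mean $\tau$ is independent of $n$ and satisfies $\delta\le\tau\le2\delta$. Take the $\psi_n$ independent for different $n$.

For $d\in D$, let $\mathcal A_{n,d}$ be the event that

$$\psi_n(F_nd)\ge c|F_n|\qquad\text{and}\qquad\sum_{a\in D}\psi_n(pa^{-1}F_nd)\le6\delta|D||F_n| .$$

Condition on $\psi_n(y_nd)=1$. The first inequality then holds by (17). By (19), the sum in the second has conditional mean at most $\delta|F_n|+2\delta|D||F_n|$. Markov's inequality gives

$$\mathbb P(\mathcal A_{n,d})\ge\delta/2.\tag{20}$$

*Many scales.* Fix $k$ with $(1-\delta/4)^k\le1/4$, and put $B=\{e\}\cup pD^{-1}$. Let $\eta>0$ be small. We choose $n_1<\cdots<n_k$ such that $\delta\tau^{k-1}|F_{n_i}|\ge1$ and

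$$\theta_{n_i}(\Gamma_{n_j},b)\le\eta\qquad(i\ne j,\ b\in B).\tag{21}$$

To do so, choose each $n_i$ so large that the following hold for all $j<i$ and $b\in B$.

- $\theta_{n_i}(\Gamma,b)\le\eta$ and $\theta_{n_i}(\Gamma_{n_j},b)\le\eta$. This is possible by (18).
- The indicators of $\Gamma_{n_i}$ and $\Gamma$ agree on the finite set $bF_{n_j}F_{n_j}^{-1}b^{-1}$. This gives $\theta_{n_j}(\Gamma_{n_i},b)=\theta_{n_j}(\Gamma,b)\le\eta$.

Define

$$f=\prod_{i=1}^k\psi_{n_i},\qquad\kappa(t)=f(pt).$$

The pair is right-stationary, and both functions have mean $\tau^k$.

The density of $\mathbb P_\kappa$ is $\prod_i\big(\psi_{n_i}(p)/\tau\big)$. So the $\psi_{n_i}$ remain independent under $\mathbb P_\kappa$. Each factor of the density is at least $1/2$, so (20) gives $\mathbb P_\kappa(\mathcal A_{n_i,d})\ge\delta/4$. Therefore

$$\mathbb P_\kappa\Big(\bigcup_{i}\mathcal A_{n_i,d}\Big)\ge\tfrac34\qquad(d\in D).\tag{22}$$

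*The scales do not interfere.* For $i\le k$, $b\in B$ and $d\in D$ put

$$R_{i,b,d}=\frac{f(bF_{n_i}d)-\tau^{k-1}\psi_{n_i}(bF_{n_i}d)}{|F_{n_i}|}
=\frac1{|F_{n_i}|}\sum_{g\in F_{n_i}}\psi_{n_i}(bgd)\Big(\prod_{j\ne i}\psi_{n_j}(bgd)-\tau^{k-1}\Big).$$

The factors in large parentheses have mean zero, are bounded by $1$ in absolute value, and are independent of $\psi_{n_i}$. The factors for $g$ and $g'$ are independent unless $\Gamma_{n_j}bg=\Gamma_{n_j}bg'$ for some $j\ne i$. So (21) gives $\mathbb ER_{i,b,d}^2\le k\eta$.

We have $\mathbb P_\kappa\le\tau^{-k}\mathbb P$, and the number of triples $(i,b,d)$ does not depend on $\eta$. For small enough $\eta$, Chebyshev's inequality therefore gives

$$\mathbb P_\kappa\big(|R_{i,b,d}|\le\delta\tau^{k-1}\text{ for all }i,b,d\big)\ge\tfrac34.\tag{23}$$

Fix $d\in D$. With $\mathbb P_\kappa$-probability at least $1/2$, the events in (22) and (23) both occur. Then, for some $n=n_i$,

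$$f(F_nd)\ge(c-\delta)\,\tau^{k-1}|F_n|\ge\tfrac c2\,\tau^{k-1}|F_n|,$$

while

$$1+\Sigma_n(d)=1+\sum_{a\in D}f(pa^{-1}F_nd)\le8\delta|D|\,\tau^{k-1}|F_n| .$$

The ratio is at least $c/(16\delta|D|)\ge\lambda$. So $(\kappa,f)$ is a $(D,\lambda)$-field.

Since $D$ and $\lambda$ were arbitrary, this contradicts Lemma 6.1. Hence $\Gamma$ or some $\Gamma_n$ has finite index, and (i) holds. Together with Proposition 5.1, this proves (iii)⇒(i) and completes the proof of Theorem A. ∎
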